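\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\pack}{pack}
\DeclareMathOperator{\cov}{cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Spectral Sets of Integers Can Be Polynomially Far from Tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fuglede's conjecture predicts that a finite set of integers with an orthogonal basis of exponentials tiles $\Z$ by translations. We show that it fails for almost every cardinality, and that it cannot be repaired by allowing multiple or approximate tilings. For any $\psi(n)\to0$ and almost every $n$, there is an $n$-element spectral set with no tiling of level below $n^{\psi(n)}$. There are also arbitrarily large spectral sets $A$ whose packings all have density at most $|A|^{-c}$, whose tilings all have level at least $|A|^c$, and whose covering density tends to infinity. The first two bounds are optimal apart from the value of $c>0$. The same statements hold for finite unions of unit intervals in $\R$.
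\end{abstract}

\section{Introduction}

\subsection{Tilings, packings and coverings}
Let $A\subset\Z$ be finite and nonempty, and let $g\colon\Z\to\Z_{\ge0}$ record a multiset of translations. We call $g$ a \emph{tiling of level $k\ge 1$} if $\one_A*g=k$, a \emph{packing} if $\one_A*g\le1$, and a \emph{covering} if $\one_A*g\ge1$. Its \emph{density} is $|A|$ times the mean value of $g$ on $[-x,x]$ as $x\to\infty$, with the upper limit for packings and the lower limit for coverings. Write $\lev(A)$ for the least level of a tiling, $\pack(A)$ for the supremum of the densities of packings, and $\cov(A)$ for the infimum of the densities of coverings.

The set $A$ is a \emph{tile} if $\lev(A)=1$, and then $\pack(A)=\cov(A)=1$. For an arbitrary set, the constant function $g=1$ and a maximal packing show that
\begin{equation}\label{trivial}
\lev(A)\le|A|,\qquad \pack(A)\ge|A|/|A-A|\ge|A|^{-1}.
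\end{equation}
Tilings of $\Z$ are rigid at every level. They are periodic \cite{N}, and the dilation lemma of Greenfeld and Tao \cite{GT} supplies an explicit period that works for all tilings by a given set. This paper concerns the extent to which Fourier analysis can detect their existence.

\subsection{Spectral sets}
Put $\e(x)=e^{2\pi ix}$. The set $A$ is \emph{spectral} if there is a set $\Gamma\subset\R$ of $|A|$ frequencies for which the matrix $(\e(a\gamma))_{a\in A,\gamma\in\Gamma}$ has orthogonal columns. If one can take $\Gamma\subset N^{-1}\Z$, we say that $A$ is \emph{spectral modulo $N$}. Similarly, a set $\Omega\subset\R^d$ is spectral if $L^2(\Omega)$ has an orthogonal basis of exponentials.

Fuglede \cite{F} conjectured that the spectral sets are exactly the tiles. Tao \cite{T} found spectral non-tiles in dimensions $d\ge5$. Both implications were later disproved for $d\ge3$ \cite{KM,FMM}, and recently for $d=2$ \cite{Z}. Two positive results hold in all dimensions \cite{LM}: the conjecture is true for convex bodies, and every spectral set tiles in a weak sense, with nonnegative real weights.

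In dimension one the evidence has favoured the conjecture. Prajapati \cite{P} has proved the characterization of integer tiles proposed by Coven and Meyerowitz \cite{CM}, which by a theorem of \L aba \cite{L} implies that these tiles are spectral. The converse implication reduces to cyclic groups \cite{DL,FS}. It holds modulo $N$ when $N$ is square-free \cite{TZ} or has two prime factors \cite{SW}, and these papers leave the general case open. The closest negative results that we know concern weak tilings \cite{KLMS,pd}. In particular, \cite{pd} gives a weak tile in a cyclic group which is neither a tile nor spectral.

\subsection{Results}
Our first theorem says that the conjecture fails for a typical cardinality, even if tilings of large level are accepted.

\begin{thm}[Almost every cardinality]\label{main}
For every $\eta>0$ there is $c>0$ with the following property. For all $n$ outside a set of upper density at most $\eta$, there is a set $A\subset\Z$ with $|A|=n$ which is spectral modulo $n^2$ and satisfies $\lev(A)\ge n^c$.
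\end{thm}

It follows that, for any function $\psi(n)\to0$, one can achieve $\lev(A)\ge n^{\psi(n)}$ for a set of $n$ of density one. In particular Fuglede's conjecture fails in $\Z/n^2\Z$ for almost every $n$, in contrast with the square-free case. The second theorem excludes approximate tilings as well.

\begin{thm}[Polynomial distance from tiles]\label{far}
There are $c>0$ and spectral sets $A_1,A_2,\dots\subset\Z$ with $|A_i|\to\infty$ such that
\[
\lev(A_i)\ge|A_i|^c,\qquad \pack(A_i)\le|A_i|^{-c},\qquad \cov(A_i)\to\infty .
\]
\end{thm}

By \eqref{trivial}, the first two bounds are optimal apart from the value of $c$.

\begin{cor}[The real line]\label{line}
If $A$ is one of the sets above, then $\Omega=A+[0,1)$ is spectral, and tilings, packings and coverings of $\R$ by arbitrary real translates of $\Omega$ obey the same bounds.
\end{cor}

\begin{proof}
If $\Gamma$ is a spectrum of $A$, then $\Gamma+\Z$ is a spectrum of $\Omega$. Given a multiset $\Lambda\subset\R$ and $x\in\R$, let $g_x(i)$ count the $\lambda\in\Lambda$ with $\lceil\lambda-x\rceil=i$. Then $g_x$ has the same mean as $\Lambda$, and $\sum_\lambda\one_\Omega(x+j-\lambda)=(\one_A*g_x)(j)$ for all $j\in\Z$. Now take a generic $x$.
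\end{proof}

Both theorems rest on the following construction, which needs only a bounded number of primes of roughly equal logarithmic size.

\begin{thm}[Spectral sets with a missing residue class]\label{construction}
There are absolute constants $k_0$, $\ell_0$ and $0<\eps<1$ such that the following holds. Let $\ell\ge\ell_0$, and let $n_0$ be a product of $k_0$ distinct primes in $[\ell,\ell^{1+\eps}]$. Then there are a set $A$ of $n_0$ integers, spectral modulo $n_0^2$, and a set $P$ of prime factors of $n_0$, such that $A$ is equidistributed modulo each $p\in P$ but misses a residue class modulo $\prod_{p\in P}p$.
\end{thm}

Here is the idea. Write an element of $\Z/p^2\Z$ as $u+py$, with \emph{low digit} $u$ and \emph{top digit} $y$. A character sum can cancel because one low digit runs through all its values, or because one top digit does. We make the choice depend on the pair of characters. This requires a set which splits into cancelling pieces in many different ways.

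Each new splitting meets a congruence obstruction. We remove it by introducing a few exceptional elements, which in turn require the spectrum to split in further ways. The process closes up for two reasons. A bounded number of kinds of exceptional element suffices for any number of splittings (Proposition \ref{frames}), and the room needed for the further splittings is smaller than the room available (Lemma \ref{systems}). The final Hadamard matrix is a product of two sparse matrices, in the spirit of the generalized tensor products of \cite{D,HS}. We have made no attempt to keep $k_0$ small.

\subsection{Organization of the paper}
Section \ref{obstruction-sec} proves an obstruction to tilings of small level. Section \ref{pair-sec} deduces Theorem \ref{construction} from the existence of certain labelled sets, which we call frames. Their low digits are constructed in Section \ref{low-sec} and their top digits in Section \ref{top-sec}. Section \ref{final-sec} proves Theorems \ref{main} and \ref{far}. The only outside results used in the proofs are standard facts about cyclotomic fields and the distribution of primes.

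\subsection{Notation}
For a finite set $X$ of primes, put
\[
[X]=\prod_{p\in X}p,\qquad Z_X=\prod_{p\in X}\{0,\dots,p-1\},\qquad G_X=\prod_{p\in X}\Z/p^2\Z .
\]
The group $G_X$ is cyclic, and we identify it with its dual by $\langle x,x'\rangle=\prod_p\e(x_px'_p/p^2)$. We write $\delta_x$ for a unit point mass.

In Sections \ref{pair-sec}--\ref{top-sec} all primes lie in $[\ell,\ell^{1+\eps}]$, and $X\lesssim Y$ means $X\le C\ell^{C\eps}Y$ for an absolute constant $C$. We take $\eps$ small and then $\ell$ large, so that any positive power of $\ell$ occurring in the argument dominates these losses.

\section{An obstruction to tilings of small level}\label{obstruction-sec}

\begin{prop}\label{obstruction}
Let $A\subset\Z$ be finite, and let $P$ be a set of primes, each dividing $|A|$ exactly once. Suppose that $A$ is equidistributed modulo each $p\in P$ and that $\lev(A)<\min P$. Then $A$ is equidistributed modulo $[P]$.
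\end{prop}

The proof adapts the stripe argument of Prajapati \cite{P} from level one to levels below $p$. Like the dilation lemma of \cite{GT}, it depends on the Frobenius identity. In this section $|f|$ denotes the sum of the values of $f$.

\begin{lem}[Stripes at small level]\label{stripes}
Let $H$ be a finite abelian group of order prime to $p$, and let $m\ge1$. Let $f,g\colon\Z/p^m\Z\times H\to\Z_{\ge0}$ satisfy $f*g=k$, where $0<k<p$. For $0\le u<p$ define $f_u$ on $\Z/p^{m-1}\Z\times H$ by $f_u(z,x)=f(u+pz,x)$. Define $g_v$ likewise, and put $g'=\sum_vg_v$. Then $p^{m-1}$ divides $|f_u||g_0|$ for every $u$. Moreover, either $f_u*g'=k$ for every $u$, or $p^m$ does not divide $|f||g_0|$.
\end{lem}

\begin{proof}
Let $\chi$ be a character of $H$ and let $\zeta\ne1$ be a $p^m$-th root of unity. One of the Fourier coefficients
\[
\hat f(\zeta,\chi)=\sum_u\zeta^u\hat f_u(\zeta^p,\chi),\qquad
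\hat g(\zeta,\chi)=\sum_v\zeta^v\hat g_v(\zeta^p,\chi)
\]
vanishes. If $\zeta^p\ne1$, then $\zeta$ has degree $p$ over $\Q(\zeta^p,\chi)$, so every term of the vanishing sum is zero. Hence $f_u*g_v$ is a function $E_{uv}(x)$ of $x\in H$ alone. If $\zeta^p=1$, then $\zeta$ has degree $p-1$ over $\Q(\chi)$, so the coefficients of the vanishing sum are all equal. Hence $E_{uv}+E_{u'v'}=E_{uv'}+E_{u'v}$.

It follows that $E_{uv}(x)=r_u(x)+c_v(x)$ with nonnegative integers $r_u(x),c_v(x)$. The projections of $f_u$ and $g_v$ to $H$ have convolution $p^{m-1}E_{uv}$. This proves the first claim, and it also gives
\[
\sum_{u,v}E_{uv}=pk,\qquad E_{0v}*E_{u0}=E_{00}*E_{uv}.
\]

Put $a=\sum_vc_v$, so that $\sum_ur_u=k-a$. Modulo $p$ we have $\sum_vE_{0v}\equiv a$ and $\sum_uE_{u0}\equiv k-a$. Summing the convolution identity over $u,v$ gives $a*(k-a)\equiv0$. Thus $a*a$ is constant modulo $p$, and so is the $p$-fold convolution $a^{*p}$. By the Frobenius identity $a^{*p}(px)\equiv a(x)$. Since $0\le a\le k<p$, the function $a$ is constant.

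If $a=k$, then all $r_u$ vanish and $f_u*g'=k$. Otherwise
\[
p^{1-m}|f||g_0|=\sum_{x,u}E_{u0}(x)\equiv(k-a)|H|\not\equiv0\pmod p. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Let $g$ be a tiling of level $k=\lev(A)$. It is bounded and satisfies a linear recurrence, so it is periodic. We work modulo a period divisible by $[P]$, and remove the low digits of the primes of $P$ one at a time.

Suppose that the primes in $P'\subset P$ have been treated. The inductive hypothesis is that, for every residue $w$ modulo $[P']$, the elements of $A$ in the class $w$, with their low digits at $P'$ deleted, form a multiset $f^w$ with $f^w*g=k$. Here $g$ does not depend on $w$. In particular $|f^w|=|A|/[P']$.

Let $p\in P\setminus P'$ and apply Lemma \ref{stripes} to each $f^w$. If the second alternative occurs for some $w$, then $p^{m-1}\nmid|g_0|$, because $p$ divides $|f^w|$. The first claim of the lemma then shows that $p$ divides $|f^w_u|$ for all $w$ and $u$. This is impossible, since $\sum_w|f^w_u|=|A|/p$. So the first alternative always holds, and the induction continues with $g'$ in place of $g$. When $P'=P$ we obtain the claim.
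\end{proof}

\section{From frames to spectral pairs}\label{pair-sec}

Fix the absolute constants
\[
D=97,\qquad \Sigma=\{0,\dots,40\}^D,\qquad s=2|\Sigma|,\qquad k_0=96Ds .
\]

\subsection{Frames}
Let $Y_1,\dots,Y_s$ be disjoint \emph{groups} of $48$ primes. Divide each $Y_j$ into four \emph{outer blocks} $W_{j,1},\dots,W_{j,4}$ of three primes each and $36$ \emph{inner blocks} $W_{j,5},\dots,W_{j,40}$ of one prime each. Put $W_{j,0}=\emptyset$.

Consider a finite set $\CC$ in which each element $c$ has a \emph{type} $t(c)\in\{0,\dots,40\}$ and, for each prime $p\in\bigcup_jY_j$, a low digit $u_p(c)$ and a top digit $y_p(c)$ in $\{0,\dots,p-1\}$. A \emph{$j$-row} is the set of elements with prescribed low digits at all primes outside $Y_j$. Two elements $c,\tilde c$ of a $j$-row are \emph{separated} if one of the following holds.
\begin{itemize}
\item[(T)] Some $q\in Y_j\setminus(W_{j,t(c)}\cup W_{j,t(\tilde c)})$ satisfies $u_q(c)=u_q(\tilde c)$ and $y_q(c)\ne y_q(\tilde c)$.
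\item[(L)] They have the same type $t\ge1$, and their low digits differ, but only at primes of $W_{j,t}$.
\end{itemize}

\begin{prop}[Existence of frames]\label{frames}
There is such a set $\CC$, called a \emph{frame}, with the following properties.
\begin{enumerate}
\item[\rm(F1)] Every $j$-row has exactly $[Y_j]$ elements.
\item[\rm(F2)] Any two distinct elements of a $j$-row are separated.
\item[\rm(F3)] Every combination of low digits and type that occurs in $\CC$ occurs at least $\ell^7/2$ times.
\item[\rm(F4)] Some vector of low digits does not occur.
\end{enumerate}
\end{prop}

We assume this for the rest of the section. By (F1) we have $|\CC|=\prod_j[Y_j]$, and each single low digit is equidistributed.

Let $P$ be a set of $48Ds$ primes, used to build $D$ frames $\CC_1,\dots,\CC_D$ on disjoint sets of primes. Put $\CC^P=\CC_1\times\dots\times\CC_D$, so that $|\CC^P|=[P]$. An element $c\in\CC^P$ has a type $\sigma(c)\in\Sigma$ and defines a point
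\[
x(c)=(u_p(c)+py_p(c))_{p\in P}\in G_P .
\]
A \emph{pool} is a nonempty set consisting of all elements with given low digits and given type. By (F3), every pool has at least $(\ell^7/2)^D$ elements.

Index the $s$ groups of each frame by $\Sigma\times\{0,1\}$. For $\tau\in\Sigma$ let $P_\tau$ be the union of the $2D$ groups with first index $\tau$. These sets partition $P$.

\subsection{Systems of partitions}
Fix $\tau$. Let $Y^{i,0},Y^{i,1}$ be the two groups of $P_\tau$ in the $i$-th frame, and let $R_i$ be the set of primes of $P_\tau$ in the first $i$ frames. An \emph{$i$-system of size $N$} consists of
\begin{itemize}
\item a set $\Omega$ of $N[R_i]$ elements and a map $\beta\colon\Omega\to G_{R_i}$,
\item for each $\sigma\in\{0,\dots,40\}^i$, a partition $\PP_\sigma$ of $\Omega$ into $N$ parts of size $[R_i]$,
\end{itemize}
subject to the following condition. If $c\ne\tilde c$ in $\CC_1\times\dots\times\CC_i$ have the same low digits outside $R_i$, and if $\nu\in\PP_{\sigma(c)}$ and $\tilde\nu\in\PP_{\sigma(\tilde c)}$, then
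\begin{equation}\label{cancel}
\sum_{\omega\in\nu\cap\tilde\nu}\langle x(c)-x(\tilde c),\beta(\omega)\rangle=0 .
\end{equation}
The pairing here uses only the primes of $R_i$.

\begin{lem}[Systems of every large size]\label{systems}
There is a $D$-system of every size $N\ge(\ell^7/2)^D$.
\end{lem}

\begin{proof}
A disjoint union of $i$-systems is an $i$-system, and $0$-systems of every size $N\ge N_0=1$ exist trivially. Suppose that $(i-1)$-systems of every size at least $N_{i-1}$ exist. Let $w=\ell^{3+3\eps}$, an upper bound for the product of any block. Let $(Y,Y')$ be either ordering of $Y^{i,0},Y^{i,1}$, and let $W_t$ be the blocks of $Y$. We construct an $i$-system of any size $N\ge w^2N_{i-1}$ divisible by $[Y]$.

Cut $[0,N]$ at all multiples of the integers $N/[W_t]$, $1\le t\le40$. The pieces have integer lengths of at least $N/w^2$. Place on each piece an $(i-1)$-system whose size is its length, and let $\Omega'$ be the union of these systems. Define $\gamma\colon\Omega'\to Z_Y$ as follows. On a piece lying in the $r$-th of the $[W_t]$ equal subintervals of $[0,N]$, the $W_t$-component $\gamma_{W_t}$ is the $r$-th element of $Z_{W_t}$. Thus $\gamma$ is constant on every part of every partition of $\Omega'$. In each partition, every value of $\gamma_{W_t}$ is taken by exactly $N/[W_t]$ parts.

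Put $\Omega=\Omega'\times Z_Y\times Z_{Y'}$, and extend $\beta$ by
\[
\beta_q(\omega,v,z)=v_q+q\gamma_q(\omega)\quad(q\in Y),\qquad
\beta_q(\omega,v,z)=qz_q\quad(q\in Y').
\]
The parts of $\PP_{(\sigma',0)}$ are the sets $\nu\times Z_Y\times Z_{Y'}$ with $\nu\in\PP_{\sigma'}$. For $t\ge1$, collect the parts of $\PP_{\sigma'}$ into $N/[W_t]$ families, each containing one part for each value of $\gamma_{W_t}$. The parts of $\PP_{(\sigma',t)}$ are the sets
\[
\nu^*\times\{v\in Z_Y: v_{W_t}=v^*\}\times Z_{Y'},
\]
where $\nu^*$ is the union of a family and $v^*\in Z_{W_t}$. In both cases there are $N$ parts of size $[R_i]$.

To check \eqref{cancel}, write $c=(c',c_i)$ and $\tilde c=(\tilde c',\tilde c_i)$. Suppose first that $c'\ne\tilde c'$. The intersection of the two parts is a disjoint union of sets $(\nu\cap\tilde\nu)\times\{(v,z)\}$, with $\nu,\tilde\nu$ parts in $\Omega'$. The new coordinates of $\beta$ are constant on each such set, so the sum vanishes by induction.

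Now suppose that $c'=\tilde c'$, so that only the primes of $Y\cup Y'$ contribute. If $u_q(c_i)\ne u_q(\tilde c_i)$ for some $q\in Y'$, the sum over $z_q$ vanishes. Otherwise $c_i$ and $\tilde c_i$ lie in a common row for the group $Y$, and (F2) applies. In case (T), the digit $v_q$ is free in both parts, and the sum over it vanishes. In case (L), the two parts belong to the same partition, so we may assume that they are equal. For fixed $(v,z)$ the summand is then a constant multiple of
\[
\prod_{q\in W_t}\e\bigl((u_q(c_i)-u_q(\tilde c_i))\gamma_q(\omega)/q\bigr).
\]
This sums to zero because $\gamma_{W_t}$ is equidistributed on $\nu^*$.

By the Chinese remainder theorem, every integer $N\ge N_i:=2w^2N_{i-1}+[Y^{i,0}][Y^{i,1}]$ is the sum of a multiple of $[Y^{i,0}]$ and a multiple of $[Y^{i,1}]$, both at least $w^2N_{i-1}$. So $i$-systems of all these sizes exist. Finally $N_D\lesssim\ell^{6D+96}=\ell^{7D-1}$.
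\end{proof}

\subsection{The spectral pair}
\begin{proof}[Proof of Theorem \ref{construction}]
Split the $k_0$ primes into two sets $P,Q$ of equal size, and form $\CC^P$ and $\CC^Q$. We write $\sigma(c)$ for types in $\CC^P$ and $\tau(c')$ for types in $\CC^Q$.

For each pool $\pi\subset\CC^P$, of type $\sigma$ say, take a $D$-system $\Omega_\pi$ of size $|\pi|$ for the set of primes $Q_\sigma$. Its partitions are indexed by the types $\tau$ of $\CC^Q$. For each $\tau$, label the parts of $\PP_\tau$ bijectively by the elements of $\pi$. Let
\[
A=\bigsqcup_\pi\ \Omega_\pi\times Z_{Q\setminus Q_{\sigma(\pi)}} .
\]
For $a=(\omega,z)$ in the piece belonging to $\pi$, let $c_\tau(a)\in\pi$ be the label of the part of $\PP_\tau$ containing $\omega$. We regard $a$ as the point $(a_P,a_Q)\in G_P\times G_Q$ with coordinates
\[
a_p=x_p(c_\tau(a))\ \ (p\in P_\tau,\ \tau\in\Sigma),\qquad
a_q=\beta_q(\omega)\ \ (q\in Q_\sigma),\qquad
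a_q=qz_q\ \ (q\in Q\setminus Q_\sigma).
\]
Define $B$ in the same way with $P$ and $Q$ interchanged, with labels $c'_\sigma(b)\in\CC^Q$. Both $A$ and $B$ have $[P][Q]=n_0$ elements, so far counted with multiplicity.

Let $a$ come from a pool of type $\sigma$, and $b$ from a pool of type $\tau$. The points $a_P$ and $x(c_\tau(a))$ agree at the primes of $P_\tau$. At every other $p\in P$ they have the same low digit, and $b_p$ is divisible by $p$. Using also the symmetric statement, we get
\begin{equation}\label{factor}
\langle a,b\rangle=\langle a_Q,x(c'_\sigma(b))\rangle\,\langle x(c_\tau(a)),b_P\rangle .
\end{equation}
Define two $n_0\times n_0$ matrices, with intermediate index $(c,c')\in\CC^P\times\CC^Q$, by
\[
\Psi_{a,(c,c')}=\one_{\{c_{\tau(c')}(a)=c\}}\,\langle a_Q,x(c')\rangle,\qquad
\Phi_{(c,c'),b}=\one_{\{c'_{\sigma(c)}(b)=c'\}}\,\langle x(c),b_P\rangle .
\]
Both indicators are nonzero exactly when $c=c_\tau(a)$ and $c'=c'_\sigma(b)$. So \eqref{factor} says that the matrix $(\langle a,b\rangle)$ equals $\Psi\Phi$.

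Each row of $\Phi$ has $[P]$ nonzero entries, all of modulus one. Consider two distinct rows $(c,c')$ and $(\tilde c,\tilde c')$. Their supports are disjoint if $c'$ and $\tilde c'$ lie in different pools, or if $c=\tilde c$. In the remaining case let $\tau$ be the common type of $c'$ and $\tilde c'$. The supports meet in a set $(\nu\cap\tilde\nu)\times Z_{P\setminus P_\tau}$. If the low digits of $c$ and $\tilde c$ differ outside $P_\tau$, the sum over the second factor vanishes. If they do not, the rows are orthogonal by \eqref{cancel}.

Thus $\Phi\Phi^*=[P]I$, and by symmetry $\Psi^*\Psi=[Q]I$. Hence $n_0^{-1/2}(\langle a,b\rangle)$ is unitary. In particular the points of $A$ are distinct, and $A$ is spectral in $G_P\times G_Q\cong\Z/n_0^2\Z$.

A pool $\pi$ contributes $|\pi|[Q]$ elements to $A$, all having the low digits of $\pi$ at the primes of $P$. So the distribution of $A$ modulo $[P]$ is that of the low digits in $\CC^P$. The remaining assertions follow from (F1) and (F4).
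\end{proof}

\section{The low digits of a frame}\label{low-sec}

We now begin the proof of Proposition \ref{frames}. Put $w_{j,t}=[W_{j,t}]$ and $K_t=\prod_jZ_{W_{j,t}}$. A vector of low digits is a point of $U=\prod_{t=1}^{40}K_t=\prod_jZ_{Y_j}$. We also write $Z_{Y_j}=O_j\times I_j$, separating the outer primes from the inner ones.

An \emph{array} is a real function on $U$, or on a product of some of the $K_t$. The operator $\partial_j$ sums an array over all its coordinates belonging to $Y_j$. For $q\in Y_j$, the \emph{$q$-slice sums} are obtained by summing over the coordinates belonging to $Y_j\setminus\{q\}$.

\subsection{Bands}
The following lemma is a substitute for a Latin hypercube when the sides have unequal lengths.

\begin{lem}[Bands]\label{band}
For $1\le t\le4$ there is a nonnegative array $S_t^*$ on $K_t$, with support $\BB_t$, such that:
\begin{enumerate}
\item[\rm(i)] $\partial_jS_t^*=w_{j,t}$ for all $j$, and $\ell^3\lesssim S_t^*\lesssim\ell^3$ on $\BB_t$.
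\item[\rm(ii)] If all coordinates outside $W_{j,t}$ are fixed, the remaining section of $\BB_t$ has $\lesssim1$ points, and one of the three coordinates in $W_{j,t}$ is constant on it.
\item[\rm(iii)] Let $\emptyset\ne T\subset\{1,\dots,s\}$ and $x\in K_t$. There is an integer array $h$ with $\partial_jh=\partial_j\delta_x$ for $j\in T$ and $\sum|h|\lesssim\ell^{3|T|}$. It is supported on points of $\BB_t$ which agree with $x$ in the groups $j\notin T$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $w_j=w_{j,t}$. Order $Z_{W_{j,t}}$ cyclically so that any $\ell$ consecutive points share a coordinate. To do so, list the pairs formed by the last two coordinates along a Hamiltonian cycle of rook moves, and run through all values of the first coordinate at each pair. This identifies $Z_{W_{j,t}}$ with $\Z/w_j\Z$.

Let $K=\lfloor\ell^3/3\rfloor$ and fix $j$. For $k\in\Z$ put $\xi_k=kw_j/K$. Define $F_k\colon\Z\to[0,1]$ to equal $(1+\{\xi_k\})/3$ at the three points $\lfloor\xi_k\rfloor-1,\lfloor\xi_k\rfloor,\lfloor\xi_k\rfloor+1$, to equal $1$ to their left, and to equal $0$ to their right. These triples are disjoint, since $w_j/K\ge3$. The differences $F_{k+1}-F_k$ descend to functions $f_{j,k}$ on $\Z/w_j\Z$, indexed by $k\in\Z/K\Z$. They take values in $\{0\}\cup[1/3,1]$ and satisfy
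\[
\sum_kf_{j,k}=1,\qquad \sum_xf_{j,k}(x)=\frac{w_j}K,\qquad
\Bigl\|\frac x{w_j}-\frac kK\Bigr\|\le\frac2K\ \text{ if }f_{j,k}(x)>0 ,
\]
where $\|\cdot\|$ is the distance to $\Z$. Put
\[
S_t^*(x_1,\dots,x_s)=\frac K{6s+1}\sum_{\|(k_1+\dots+k_s)/K\|\le3s/K}\ \prod_jf_{j,k_j}(x_j).
\]
Then (i) holds. The support contains every point with $\|\sum_jx_j/w_j\|\le s/K$, and all its points satisfy $\|\sum_jx_j/w_j\|\le5s/K$. A section as in (ii) therefore lies in a cyclic interval of length $\lesssim1$, which proves (ii).

For (iii), freeze the coordinates outside $T$ and lift the others to $\Z^T$. Let $\phi(z)=\sum_jz_j/w_j$, shifted by an integer so that $0\le\phi(x)<1$. Let $X$ be the set of $z\in\Z^T$ with $z\le x$ coordinatewise and $\phi(z)\ge0$. Then $|X|\le\prod_{j\in T}w_j$. The mixed difference
\[
\nabla(z)=\sum_{\omega\in\{0,1\}^T}(-1)^{\omega_1+\omega_2+\cdots}\,\one_X(z+\omega)
\]
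sums to zero along every axis-parallel line. It agrees with $\delta_x$ outside the strip $-s/K\le\phi<0$. Take $h$ to be the projection of $\delta_x-\nabla$ to $K_t$.
\end{proof}

For $t>4$ put $\BB_t=K_t$ and $S_t^*=1$. For every $t$ there is an \emph{integer} array $S_t$, possibly with negative entries, which is supported on $\BB_t$ and satisfies $\partial_jS_t=w_{j,t}$ for all $j$. For $t\le4$ it is obtained by applying (iii) to each point of the constant array $1$, and for $t>4$ we take $S_t=1$. Put $\BB=\prod_t\BB_t$ and $\BB^{\rm out}=\prod_{t\le4}\BB_t$.

\subsection{Rounding}
The inner primes serve to spread out rounding errors.

\begin{lem}[Rounding]\label{round}
Let $d$ be an array supported on $\BB$ with $\partial_jd=0$ for all $j$. There is an integer array $d'$ supported on $\BB$ such that $\partial_jd'=0$ for all $j$, the $q$-slice sums of $d'$ are divisible by $q$ for every prime $q$ of the frame, and $|d-d'|\lesssim1$.
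\end{lem}

\begin{proof}
For $T\subset\{1,\dots,s\}$, let $\mathcal N_T$ be the space of arrays supported on $\BB^{\rm out}$ and annihilated by $\partial_j$ for $j\in T$. We first show that each element of $\mathcal N_T$ lies within $\lesssim\ell^{24|T|}$ of an integer element, in the supremum norm.

This is clear for $T=\emptyset$. Otherwise freeze the coordinates outside $T$ and order each $O_j$ linearly. Form the $|T|$-dimensional partial sums, round them down, and take mixed differences. The result is an integer array within $2^s$ of the original. It is annihilated by $\partial_j$ for $j\in T$, because the partial sums vanish on the far faces of the box. It has $\lesssim\ell^{12|T|}$ nonzero entries outside $\BB^{\rm out}$, each of size $\lesssim1$. Move these into $\BB^{\rm out}$ by applying Lemma \ref{band}(iii) in each of the four blocks. This proves the assertion. By rescaling, every element of $\mathcal N_T$ lies within $\lesssim\ell^{36|T|}$ of the lattice
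\[
\Lambda_T=\Bigl\{\lambda\in\mathcal N_T:\ \text{all entries of $\lambda$ are integer multiples of }\prod_{j\in T}|O_j|\Bigr\}.
\]

Next write $I_j=I'\times I''$, with $18$ primes in each factor, and order both factors linearly. Choose nonnegative integer functions $h'$ on $I'$ and $h''$ on $I''$, with values $\lesssim1$ and with sums $|I''|$ and $|I'|$ respectively. The functions
\[
(\delta_x-\delta_{x+1})\otimes(\delta_z-\delta_{z+1}),\qquad
(\delta_x-\delta_{x+1})\otimes h'',\qquad h'\otimes(\delta_z-\delta_{z+1})
\]
form a basis $\mathcal V_j$ of the space of functions on $I_j$ with sum zero. Their $q$-slice sums are divisible by $q$ for every inner $q\in Y_j$, and $\sum_{v\in\mathcal V_j}|v|\lesssim1$ pointwise.

Decompose $d=\sum_Td_T$, where $d_T$ is constant along $I_j$ for $j\in T$ and has sum zero along $I_j$ for $j\notin T$. The equations $\partial_jd=0$ say that
\[
d_T=\sum_v\lambda_v^*\otimes\bigotimes_{j\in T}\frac{\one_{I_j}}{|I_j|}\otimes v
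\qquad\text{with }\lambda_v^*\in\mathcal N_T,
\]
where $v$ runs over the tensor products of elements of $\mathcal V_j$, $j\notin T$. Approximate each $\lambda_v^*$ by some $\lambda_v\in\Lambda_T$, fix a point $0\in I_j$ for each $j$, and subtract from $d$ the integer array
\begin{equation}\label{move}
\sum_v\lambda_v\otimes\bigotimes_{j\in T}\delta_0\otimes v .
\end{equation}
This array is supported on $\BB$ and annihilated by every $\partial_j$.

Its slice sums have the required divisibility. For $j\in T$, this holds at outer primes because $|O_j|$ divides $\lambda_v$, and at inner primes because $\partial_j\lambda_v=0$. For $j\notin T$, it holds at outer primes because $v$ has sum zero along $I_j$, and at inner primes by the choice of $\mathcal V_j$.

Since $|I_j|\ge\ell^{36}$, the new component $d_T$ is $\lesssim1$ in absolute value. The only other components that change are indexed by proper subsets of $T$. Treat the sets $T$ in order of decreasing size, and let $d'$ be the sum of the arrays \eqref{move}.
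\end{proof}

\subsection{Multiplicities}
The array $m_t$ below will count the elements of type $t$ with given low digits.

\begin{prop}\label{mass}
There are nonnegative integer arrays $m_0,\dots,m_{40}$ on $U$, with sum $m$, such that:
\begin{enumerate}
\item[\rm(i)] $\partial_jm=[Y_j]$ for all $j$.
\item[\rm(ii)] $m_0$ has support $\BB$, and $m_0\gtrsim\ell^{12}$ there.
\item[\rm(iii)] For $t\ge1$, $m_t$ does not depend on the coordinates in $K_t$. Its support is $K_t\times\prod_{t'\ne t}\BB_{t'}$, where its values lie in $[\ell^7/2,2\ell^7]$.
\item[\rm(iv)] For $q\in W_{j,t}$, the $q$-slice sums of $m-m_t$ are divisible by $q$.
\end{enumerate}
\end{prop}

\begin{proof}
We start from a signed solution of (i) and (iv). Choose integers $\lambda_1,\dots,\lambda_{40}$ with sum $1$ such that $\lambda_t$ is divisible by $w_{j,t'}$ for all $j$ and all $t'\ne t$. Put
\[
m_0=0,\qquad m_t=\one_{K_t}\otimes\mu_t,\qquad \mu_t=\lambda_t\bigotimes_{t'\ne t}S_{t'} .
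\]
Then (i) and (iv) hold.

Next we correct the size of $\mu_t$. Let $I_j^t$ be the product of the inner coordinates of $Y_j$ outside $W_{j,t}$, ordered linearly. The functions $\delta_x-\delta_{x+1}$ and the indicator of one set of $w_{j,t}$ points form a basis of the functions on $I_j^t$. Each has sum divisible by $w_{j,t}$, and their absolute values sum to at most $3$ at each point. At each point of $\prod_{t'\le4,\,t'\ne t}\BB_{t'}$, expand $\mu_t-\ell^7$ in the tensor product of these bases and round the coefficients. This gives an integer array $g_t$ supported on $\prod_{t'\ne t}\BB_{t'}$, with $|\mu_t-g_t-\ell^7|\le3^s$ there, and with $\partial_jg_t$ divisible by $w_{j,t}$.

Replace $\mu_t$ by $\mu_t-g_t$, and add $S_t\otimes g_t$ to $m_0$. The change in $m$ is $(S_t-1)\otimes g_t$, which sums to zero along each $Z_{W_{j,t}}$. So (i) is preserved, as is (iv) for the blocks other than the $t$-th. For $q\in W_{j,t}$, the change in $m-m_t$ is $S_t\otimes g_t$, whose $q$-slice sums are multiples of $\partial_jg_t$. Thus (iv) is preserved for this block too. After doing this for every $t$, we have (i), (iii) and (iv), and $m_0$ is supported on $\BB$.

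Finally consider the real array
\[
m_0^*=\bigotimes_tS_t^*-\sum_tS_t^*\otimes\mu_t .
\]
It is supported on $\BB$, where the first term is $\gtrsim\ell^{12}$ and the second is $\lesssim\ell^{10}$. By (i) it satisfies $\partial_jm_0^*=\partial_jm_0$ for all $j$. Apply Lemma \ref{round} to $d=m_0-m_0^*$, and replace $m_0$ by $m_0-d'$. This gives (ii) and preserves the other properties.
\end{proof}

Let $\CC$ have $m_t(u)$ elements of type $t$ with low digits $u$. Then (F1) and (F3) hold. So does (F4), since no element lies outside both $\BB_1$ and $\BB_2$.

\section{The top digits of a frame}\label{top-sec}

It remains to arrange (F2). The top digits at the primes of $Y_j$ can be chosen independently in each $j$-row. Fix such a row, and drop $j$ from the notation.

For $t\le4$ let $J_t\subset Z_{W_t}$ be the section of $\BB_t$ in this row, and put $J=\prod_{t\le4}J_t$. Choose a prime $r_t\in W_t$ whose coordinate is constant on $J_t$. Let $\Gamma$ be the set of the other eight outer primes, and let $\Delta$ be the set of inner primes.

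The elements of type $0$ lie over $J\times I$, with $\gtrsim\ell^{12}$ elements over each point. The elements of type $t\ge1$ can be partitioned into \emph{lines}. A line has fixed low digits outside $W_t$ and contains one element over each point of $Z_{W_t}$. There are at most $2\ell^7$ lines in any one position.

\subsection{Bundles}
For $X\subset Y$, an \emph{$X$-bundle} is a set of $[X]$ elements of the row, together with a choice of their top digits at the primes of $X$, such that:
\begin{itemize}
\item the elements have the same low digits outside $X$, called the \emph{location} of the bundle;
\item $W_{t(c)}\subset X$ for every element $c$;
\item any two elements are separated, with $q\in X$ in case (T).
\end{itemize}
An element of type $0$ is an $\emptyset$-bundle. A line of type $t$, with arbitrary top digits, is a $W_t$-bundle by (L). If $q\notin X$, then $q$ disjoint $X$-bundles with a common location can be \emph{glued along $q$} to form an $(X\cup\{q\})$-bundle, by giving them the $q$ different values of $y_q$.

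Let $q_1,\dots,q_d$ be distinct inner primes and let $\Xi$ be a finite nonempty set. A \emph{node of depth $i$} is a subset of $\Xi\times Z_{\{q_1,\dots,q_d\}}$ obtained by fixing the coordinates at $q_1,\dots,q_i$. An integer function on this product is \emph{$M$-nested} if its values are divisible by $M$ and its sum over each node of depth $i\ge1$ is divisible by $Mq_i\cdots q_d$.

Suppose that a collection of $X$-bundles has locations differing only at the primes of a set $\Gamma'\subset\Gamma\setminus X$ and at $q_1,\dots,q_d\notin X$. Suppose also that the number of bundles at each location is a $[\Gamma']$-nested function, where $\Xi$ records the outer coordinates. Then the collection can be glued into $(X\cup\Gamma'\cup\{q_1,\dots,q_d\})$-bundles with a common location. One first glues along the primes of $\Gamma'$ at each location, and then along $q_d,\dots,q_1$ in turn.

\begin{lem}[Small nested functions]\label{nested}
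Let $h,M\ge1$ be integers with $h$ coprime to $Mq_1\cdots q_d$, let $L\ge0$, and let $\rho$ be any integer function on $\Xi\times Z_{\{q_1,\dots,q_d\}}$. There is an $M$-nested function $f\equiv\rho\pmod h$ with $L\le f\lesssim L+hM\ell$.
\end{lem}

\begin{proof}
Put $M_i=Mq_i\cdots q_d$ and $M_{d+1}=M$, and regard single points as nodes of depth $d+1$. The sum of $f$ over a node of depth $i$ must lie in a prescribed class modulo $hM_i$. This class is compatible with the sum of the classes of the children of the node.

Fix a real number $\lambda$. Choose the sum over each node of depth one within $hM_1$ of $\lambda$ times the size of the node. Given the sum over a node of depth $i$, divide it among the children so that each lies in its prescribed class and within $hM_{i+1}$ of an equal share. This can be done by rounding the partial sums to the appropriate classes. A node of depth $i\le d$ has at least $q_{i+1}\cdots q_d$ points, so the final values satisfy
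\[
|f-\lambda|\le hM(1+q_1+\dots+q_d).
\]
Take $\lambda$ to be $L$ plus this bound.
\end{proof}

\subsection{Completing the row}
We partition the row into bundles of two kinds. A \emph{short} bundle has $X=\Gamma\cup\Delta$, and a \emph{long} bundle has $X=\Gamma\cup\Delta\cup\{r_t\}$ for some $t\le4$.

\medskip\noindent\emph{Step 1: the elements of nonzero type.}
For each $t\ge1$ apply Lemma \ref{nested} with $h=1$, $L=2\ell^7$, $M=[\Gamma\setminus W_t]$, $\Xi=\prod_{t'\le4,\,t'\ne t}J_{t'}$, and the primes of $\Delta\setminus W_t$. The resulting function $f$ is $\lesssim\ell^7$ if $t\le4$, and $\lesssim\ell^9$ if $t>4$.

At each location, bring the number of $W_t$-bundles up to $f$ by supplementing the lines with bundles glued from $[W_t]$ elements of type $0$ over a single point. This uses $\lesssim\ell^{10}$ elements over any point. Now glue all these bundles. For $t>4$ we obtain short bundles. For $t\le4$ we obtain long bundles, and their number is $\lesssim\ell^7|\Xi|/M\lesssim\ell$.

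Let $f_0\gtrsim\ell^{12}$ count the remaining elements, which have type $0$ and lie over $J\times I$. Let $q\in\Gamma\cup\Delta$, say $q\in W_t$. Every element removed so far whose type is not $t$ has taken part in exactly one gluing along $q$. The elements of one such gluing have a common low digit at $q$, none has type $t$, and their number is divisible by $q$. By Proposition \ref{mass}(iv), the $q$-slice sums of $f_0$ are therefore divisible by $q$.

\medskip\noindent\emph{Step 2: the residues.}
Order the inner primes as $q_1,\dots,q_{36}$. For each $q\in\Gamma\cup\Delta$, apply Lemma \ref{nested} on each nonempty $q$-slice of $J\times I$. Use $h=q$, $\rho=f_0$, $L=0$, $M=[\Gamma\setminus\{q\}]$, and the inner primes other than $q$ in the given order. This gives a function $f_q\equiv f_0\pmod q$ with $0\le f_q\lesssim\ell^{10}$.

There are enough elements to set aside disjoint collections counted by the functions $f_q$. Within each $q$-slice, the collection for $q$ can be glued into $((\Gamma\cup\Delta)\setminus\{q\})$-bundles with a common location. Their size is prime to $q$ and the slice sum is divisible by $q$, so their number is divisible by $q$. Gluing along $q$ turns them into short bundles.

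\medskip\noindent\emph{Step 3: the remainder.}
We claim that $f=f_0-\sum_qf_q$ is $[\Gamma]$-nested with respect to $q_1,\dots,q_{36}$. If $r\in\Gamma$, then $r$ divides $f_0-f_r$ and every $f_q$ with $q\ne r$. It remains to see that $q_i$ divides the sum of $f$ over each node of depth $i$, since nodes of smaller depth are unions of these. This holds for $f_0-f_{q_i}$ pointwise. It holds for each $f_q$ with $q\ne q_i$, because the node is a disjoint union of nodes in $q$-slices on which the sum of $f_q$ is divisible by $q_i$. Thus the remaining elements can also be glued into short bundles.

\medskip\noindent\emph{Step 4: the last four primes.}
Consider the box $Z_{\{r_1,r_2,r_3,r_4\}}$. We assign to each long bundle containing the index $r_t$ an axis-parallel line in direction $r_t$, so that the assigned lines are pairwise disjoint. Disjoint lines in different directions are used in a similar way in Szab\'o's factorizations \cite{Sz}. The assignment can be made greedily: there are $\lesssim\ell$ long bundles, each line meets $\lesssim\ell$ others, and there are at least $\ell^3$ lines in each direction.

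Since the row has $[Y]$ elements, the number of uncovered points equals the number of short bundles. Assign these points to the short bundles bijectively. The fixed coordinates of the line or point assigned to a bundle define its remaining top digits.

Two disjoint lines or points differ in some coordinate $r_t$ that is fixed on both. Neither of the corresponding bundles has $r_t$ in its index set $X$. So neither contains an element of type $t$, and all their elements have the low digit at $r_t$ that is common to $J_t$. Elements of different bundles are therefore separated by (T). This proves (F2), and completes the proofs of Proposition \ref{frames} and Theorem \ref{construction}.

\section{Proofs of the main theorems}\label{final-sec}

We use the following standard fact repeatedly:
\begin{equation}\label{sum}
\text{if $X$ is spectral modulo $N$ and $Y$ modulo $N'$, then $X+NY$ is spectral modulo $NN'$.}
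\end{equation}
The sum is direct, and a spectrum is formed by the numbers $\gamma+\gamma'/N$, where $\gamma$ and $\gamma'$ run over the two spectra. Spectrality modulo $N$ depends only on the residues modulo $N$.

Let $A$, $n_0$ and $\ell$ be as in Theorem \ref{construction}, and let $Y$ be spectral modulo some integer, with $|Y|$ coprime to $n_0$. The set $A+n_0^2Y$ has the same distribution modulo $[P]$ as $A$. So Proposition \ref{obstruction} gives
\begin{equation}\label{level}
\lev(A+n_0^2Y)\ge\ell .
\end{equation}

\subsection{Almost every cardinality}
\begin{proof}[Proof of Theorem \ref{main}]
Fix a large integer $J$, put $\theta_i=2^{-i}/(8k_0)$ for $1\le i\le J$, and choose $n\le x$ uniformly at random. Let $X_i$ be the number of $k_0$-element sets of primes in $[x^{\theta_i},x^{\theta_i(1+\eps)}]$ that all divide $n$. These intervals are disjoint, and a product of $2k_0$ of their primes is at most $x^{1/4}$. By Mertens' theorem, as $x\to\infty$,
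\[
\mathbb EX_i=\frac{\log^{k_0}(1+\eps)}{k_0!}+o(1),\qquad
\mathbb EX_i^2=O(1),\qquad
\mathbb EX_iX_{i'}=\mathbb EX_i\,\mathbb EX_{i'}+o(1)\quad(i\ne i').
\]
Chebyshev's inequality shows that all the $X_i$ vanish with probability $O(1/J)+o(1)$. Also, $n$ is divisible by the square of a prime $p\ge x^{\theta_J}$ with probability $o(1)$.

Choose $J$ so that the total exceptional probability is at most $\eta$ for large $x$. Every other $n$ factors as $n_0n_1$, where $n_0$ is as in Theorem \ref{construction} with $\ell\ge n^{\theta_J}$, and $n_1$ is coprime to $n_0$. The set $A+n_0^2\{0,\dots,n_1-1\}$ has $n$ elements and is spectral modulo $n_0^2n_1$, which divides $n^2$. By \eqref{level} its least level is at least $n^{\theta_J}$.
\end{proof}

\subsection{Packings and coverings}
Fix one set $A_0$ given by Theorem \ref{construction}, and let $N_0$ be its modulus. By Proposition \ref{obstruction} it does not tile $\Z/N_0\Z$. Let $\alpha$ be the largest number of disjoint translates of $A_0$ in this group, and let $\kappa_0$ be the least number of translates needed to cover it. Then
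\[
\alpha|A_0|<N_0<\kappa_0|A_0| .
\]
We amplify these two gaps by imitating the lexicographic product of graphs. For $M=KN_0$, a \emph{lift} is a set $V\subset\Z$ containing one representative of each of the $K|A_0|$ classes modulo $M$ that lie over $A_0$. By \eqref{sum}, every lift is spectral modulo $M$.

\begin{lem}[Sparse packings]\label{packing}
There are $c_1>0$ and arbitrarily large sets $X$, each spectral modulo some integer, with $\pack(X)\le|X|^{-c_1}$.
\end{lem}

\begin{proof}
Put $L=2N_0$. Let $\mathcal D$ be the set of integers that are not divisible by $M$ and lie in $A_0-A_0$ modulo $N_0$. We claim that, for large $K$, some lift $V$ satisfies $V-V\supset\mathcal D\cap[-LM,LM]$.

Represent each class $v\in[0,M)$ over $A_0$ by $v+Mg_v$, with the $g_v$ independent and uniform in $\{0,\dots,4L\}$. For a given $d\in\mathcal D\cap[-LM,LM]$ there are at least $K/3$ disjoint pairs of classes with difference $d$ modulo $M$. Each pair has difference exactly $d$ with probability at least $(4L+1)^{-2}$. There are only $O(K)$ values of $d$, so the claim follows from the union bound.

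The set $X_k=V+MV+\dots+M^{k-1}V$ is spectral modulo $M^k$. By induction on $k$,
\[
X_k-X_k\supset\mathcal D\cap[-LM^k,LM^k].
\]
Indeed, let $k\ge2$ and let $d$ lie in the right-hand side. Choose $d_1\in[-LM^{k-1},LM^{k-1}]$, divisible by $N_0$ but not by $M$, within $L$ of $d/M$. Then $d_1\in X_{k-1}-X_{k-1}$ and $d-Md_1\in V-V$. It follows that $X_k-X_k$ also contains $M^id$ whenever $0\le i<k$, $d\in\mathcal D$ and $|M^id|\le M^k$.

Consider the translations of a packing by $X_k$ that lie in a given interval of $M^k$ consecutive integers. For $i<k$, those in one class modulo $M^i$ occupy at most $\alpha$ classes modulo $M^{i+1}$. This is because the differences between these classes, divided by $M^i$, avoid $A_0-A_0$ modulo $N_0$. So the interval contains at most $\alpha^k$ translations. Hence $\pack(X_k)\le(\alpha|A_0|/N_0)^k$, while $|X_k|=|V|^k$.
\end{proof}

\begin{lem}[Wasteful coverings]\label{covering}
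There are sets $Y$, each spectral modulo some integer, with $\cov(Y)$ arbitrarily large.
\end{lem}

\begin{proof}
Let $Y$ be spectral modulo $N$, and let $\kappa$ be the least number of translates of $Y$ that cover $\Z/N\Z$. We claim that, for large $K$, there is a lift $V$ such that at least $r=\kappa_0\kappa$ translates of $V+MY$ are needed to cover $\Z/MN\Z$.

Choose the representatives in $V$ independently and uniformly modulo $MN$. Fix $C\subset\Z/MN\Z$ with $|C|<r$. Call a class modulo $M$ \emph{rich} if it contains at least $\kappa$ elements of $C$. Fewer than $\kappa_0$ classes are rich, so some residue $x_0$ modulo $N_0$ lies outside the sum of $A_0$ and the rich classes.

Let $x\equiv x_0\pmod{N_0}$. The part $C_u$ of $C$ in a class $u$ modulo $M$ covers $x$ only if $x-u$ lies over $A_0$ and $x-v\in MY+C_u$, where $v\in V$ represents $x-u$. In that case $u$ is not rich, so $MY+C_u$ is a proper subset of the class $u$. The point $x-v$ is uniformly distributed in this class, independently for different $u$. Thus $x$ is uncovered with probability at least $N^{-r}$.

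We can choose at least $K/r^2$ such points $x$ for which the sets $x-C$ are disjoint modulo $M$. So $C$ gives a covering with probability at most $(1-N^{-r})^{K/r^2}$. The number of sets $C$ is polynomial in $K$, and the claim follows.

Passing from $Y$ to $V+MY$ therefore multiplies $\kappa|Y|/N$ by at least $\kappa_0|A_0|/N_0>1$. Iterate, and at the end reduce $Y$ into $[0,N)$. In a covering of $\Z$, the translates meeting an interval of length $N$ cover $\Z/N\Z$, and their base points lie in an interval of length $2N$. Hence $\cov(Y)\ge\kappa|Y|/(2N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{far}]
Take $Y$ from Lemma \ref{covering}, and take $X$ from Lemma \ref{packing} with $|X|\ge|Y|$. Let $N$ be the modulus of $X$, and put $\ell=|X||Y|+1$. When $\ell$ is large, Theorem \ref{construction} applies to $k_0$ primes in $[\ell,2\ell]$ and gives a set $A$ with modulus $n_0^2$. By \eqref{sum}, the set
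\[
A'=A+n_0^2(X+NY)
\]
is spectral, and it has at most $(2\ell)^{k_0+1}$ elements. By \eqref{level}, $\lev(A')\ge\ell$.

The set $A'$ is a disjoint union of translates of a dilate of $X$, and also of translates of a dilate of $Y$. Considering each residue class modulo the dilation factor separately, we obtain
\[
\pack(A')\le\pack(X)\le(\ell-1)^{-c_1/2},\qquad \cov(A')\ge\cov(Y).
\]
Letting $\cov(Y)\to\infty$ proves the theorem.
\end{proof}

\end{document}
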